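# The q-wild fundamental group for every q and all slopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ramis and Sauloy proved density and freeness theorems for the local Galois group of linear q-difference equations with integral slopes and $|q|\ne1$. We prove density and freeness theorems for all slopes and every $q\in\mathbb C^*$ that is not a root of unity. This includes $|q|=1$, with no Diophantine condition: there the Stokes generators come from small divisors, and we determine their weights exactly. We deduce a solution of the local inverse problem.

## 1. Introduction

Let $K=\mathbb C(\{z\})$, $\hat K=\mathbb C((z))$ and $\sigma f(z)=f(qz)$, where $q$ is not a root of unity. A *q-difference module* is a finite-dimensional vector space with a $\sigma$-semilinear bijection $\Phi$. Let $\mathcal E$ and $\hat{\mathcal E}$ be the categories of such modules over $K$ and $\hat K$. Replacing $\Phi$ by $\Phi^{-1}$ replaces $q$ by $q^{-1}$, so we assume $|q|\ge1$.

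Algebraic groups are linear and complex. "Generated" refers to the Zariski closure, and gothic letters denote Lie algebras.

### 1.1 Known results

* **$|q|>1$, integral slopes.** Ramis and Sauloy [RS2] proved that the formal Galois group and the q-alien derivations generate the Galois group, together with a first freeness theorem. In [RS3] they obtained free generators and solved the local inverse problem.
* **$|q|>1$, arbitrary slopes.** The formal group and normal forms are due to van der Put–Reversat [PR] and Bugeaud [Bu]. Sauloy [S2] described the wild fundamental group for "good" $q$, those for which no Laurent coefficient of a power of the theta function vanishes. Bad values exist [SZ]. The inverse problem is left open in [S2, §1.2].
* **$|q|=1$.** Under Diophantine conditions, formal solutions converge (Bézivin [Be]) and the analytic and formal classifications agree (Di Vizio [DV]). In these situations there is no Stokes phenomenon. I know of no earlier density or freeness theorem beyond them.

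### 1.2 Statements

Fix $\log q$, hence $q^d$ for $d\in\mathbb Q$. Fix a decomposition $\mathbb C^*=q^{\mathbb Q}\times C_0$. The group $C_0$ contains all roots of unity.

A **formal datum** is a finite-dimensional complex space $W$ with three operators:

* a semisimple $\lambda$ with rational eigenvalues, called the *slopes*;
* an invertible $a$ with spectrum in $C_0$;
* an operator $m$ of finite order.

We require that $a$ and $m$ commute with $\lambda$, and that $mam^{-1}=e^{2\pi i\lambda}a$. The datum represents the system $\sigma x=z^\lambda ax$ with monodromy $m$. Formal data form a tensor category equivalent to $\hat{\mathcal E}$ (Lemma 2.1).

Write $a=a_se^\nu$ for the Jordan decomposition. On $\ker\lambda$ the operators $a$ and $m$ commute. For $c\in\mathbb C^*/q^{\mathbb Z}$, the **weight space** $W_c\subset\ker\lambda$ is the sum of the joint eigenspaces $\{a_s=\alpha,\ m=e^{2\pi id}\}$ with $\alpha q^{-d}\in c$. For $|q|=1$, put
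$$\Lambda=\Big\{c\in\mathbb C^*:\ \liminf_{n\to+\infty}|q^n-c|^{1/n}=0\Big\}\Big/q^{\mathbb Z}.$$
The preimage of $\Lambda$ in $\mathbb C^*$ is a dense $G_\delta$ subset of the unit circle.

A **Stokes datum** on $W$ is the following.

* If $|q|>1$: endomorphisms $\Delta_{\delta,d}$, indexed by rationals $0\le d<\delta$, such that $[\lambda,\Delta_{\delta,d}]=-\delta\Delta_{\delta,d}$ and $m\Delta_{\delta,d}m^{-1}=e^{2\pi id}\Delta_{\delta,d}$.
* If $|q|=1$: endomorphisms $\Delta_{c,i}\in\operatorname{End}(W)_c$, indexed by $c\in\Lambda$ and $i\in\mathbb R$, all but finitely many of them zero.

No other relation is imposed. Let $\mathcal W$ be the category of formal data equipped with Stokes data. The $\Delta$'s act on tensor products by the Leibniz rule.

**Theorem 1 (freeness and density).** *For every $q$ that is not a root of unity, there is a tensor equivalence $\mathcal W\simeq\mathcal E$ under which formalisation corresponds to forgetting the Stokes datum. The Galois group of a module is generated by its formal Galois group and the groups $\exp(\mathbb C\Delta)$. For $|q|>1$ the equivalence is given by the system*
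$$\sigma x=z^\lambda a\,\exp\Big(\sum z^d\Delta_{\delta,d}\Big)x.$$

The second sentence follows from the first, because a closed subgroup of $GL(W)$ is determined by the subspaces of tensor constructions that it stabilises.

Let $\hat{\mathbb G}$ be the Tannakian group of formal data. Formalisation gives a fibre functor on $\mathcal E$, a Tannakian group $\mathbb G$, and a morphism $\hat{\mathbb G}\to\mathbb G$. A **marked group** is a proalgebraic group $G$ with a morphism $\rho:\hat{\mathbb G}\to G$. Morphisms of marked groups must respect the markings. For algebraic $G$, a marking is a triple $(\lambda,a,m)\in\mathfrak g\times G\times G$ that is a formal datum in every representation. The Galois groups of modules are the algebraic quotients of $\mathbb G$.

**Theorem 2 (sharp density on the unit circle).** *Let $|q|=1$. A marked algebraic group $(G,\rho)$ is a quotient of $\mathbb G$ if and only if it is generated by $\rho(\hat{\mathbb G})$ and the sets $\exp\mathfrak g_c$, $c\in\Lambda$.*

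We call such a group **$\Lambda$-generated**.

Following Ramis (see [RS3]), let $L(G)$ be the subgroup generated by the tori of $G$, and put $V(G)=G/L(G)$. Consider the condition

**(V)** $V(G)$ is commutative, $\dim V(G)\le1$, and $G/G^0$ is generated by two elements.

**Theorem 3 (local inverse problem).**

1. *Let $|q|\ne1$. Then $G$ is a Galois group over $K$ if and only if (V) holds, $G^0/R_uG$ is central in $G/R_uG$, and some cocharacter of a maximal torus $T$ is negative on all nonzero weights of $T$ in $\mathfrak g$.*
2. *Let $|q|=1$ and $1\notin\Lambda$. Then $G$ is a Galois group over $K$ if and only if (V) holds and there exist:*
   * *a torus $S$ whose normal closure is $L(G)$;*
   * *elements $g_1,g_2$ of finite order that centralise $S$, generate $G/G^0$, and have commutator in a central torus of $G$.*

   *In particular, a connected $G$ occurs if and only if $\dim V(G)\le1$.*
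3. *Let $|q|=1$ and $1\in\Lambda$. Then every connected $G$ occurs.*

For disconnected groups in case 3, the criterion is that of Theorem 2. Note that every connected reductive group is a local Galois group when $|q|=1$, whereas $G^0$ must be solvable when $|q|\neq1$.

The main new result is the case $|q|=1$. For $|q|>1$, what is new is the explicit countable presentation, valid also for bad $q$, and Theorem 3(1). Our generators are not the residues used in [RS2]. For $|q|=1$ they depend on choices, although Theorem 2 does not.

The main analytic tool is Theorem 5.1, a convergence theorem for nonlinear equations on homogeneous spaces that needs no Brjuno condition. Three general methods are borrowed:

* polynomial dependence on a parameter in small divisor problems (Ilyashenko, Pérez-Marco [PM]);
* construction by successive conjugations (Anosov–Katok [AK]);
* recognition of free groups by embedding problems (Iwasawa; Wibmer [W] for proalgebraic groups).

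## 2. Formal data and gauges

Let $K_\infty$ and $\hat K_\infty$ be the Puiseux fields, with $\sigma z^d=q^dz^d$ and $\tau z^d=e^{2\pi id}z^d$. For a formal datum put
$$A_0=z^\lambda a,\qquad\Phi_0=A_0^{-1}\sigma,\qquad M(W)=\{x\in W\otimes K_\infty:\tau x=mx\}.$$
Define $\hat M(W)$ in the same way over $\hat K_\infty$. Both spaces are stable under $\Phi_0$.

**Lemma 2.1.** *The functor $W\mapsto(\hat M(W),\Phi_0)$ is a tensor equivalence onto $\hat{\mathcal E}$.*

*Proof.* We use the formal classification ([PS, Ch. 12], [SV]): over $\hat K_\infty$, every module is given by a system $\sigma x=z^\lambda ax$, with $\lambda$ semisimple and rational and with $a$ constant and commuting with $\lambda$. A substitution $x=z^\beta x'$ moves the spectrum of $a$ into $C_0$.

Comparing valuations and then coefficients shows that any solution of such a system is constant, killed by $\lambda$ and fixed by $a$. Hence morphisms between such systems are constant and commute with $\lambda$ and $a$.

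A descent datum to $\hat K$ is a continuous semilinear action $m^{-1}\tau$ of $\tau$ that commutes with $\Phi_0$. Commutation says that $m$ is a morphism from $(\lambda,a)$ to $(\lambda,e^{2\pi i\lambda}a)$. Continuity says that $m$ has finite order. ∎

So an object of $\mathcal E$ is a formal datum $W$ together with a $\Phi_0$-stable $K$-form of $\hat M(W)$.

Let $G$ be a marked algebraic group. Choose $r$ with $m^r=1$; then $e^{2\pi ir\lambda}=1$. Put
$$t=z^{1/r},\quad p=q^{1/r},\quad\omega=e^{2\pi i/r},\quad W[k]=\ker(m-\omega^k),\quad\Phi(F)=A_0^{-1}\sigma(F)A_0 .$$
A vector series is *equivariant* if $x(\omega t)=mx(t)$. A matrix series is equivariant if $F(\omega t)=mF(t)m^{-1}$. A **gauge** is an equivariant $F\in G(\mathbb C[[t]])$ with $F(0)=1$ such that
$$A_F:=\sigma(F)A_0F^{-1}=A_0\,\Phi(F)F^{-1}$$
converges.

For a gauge $F$, the $K$-forms $F^{-1}M(W)$ are $\Phi_0$-stable for all representations $W$ of $G$. They define a marked morphism $\varphi_F:\mathbb G\to G$. By construction and Galois descent:

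**(2.1)** A $\hat{\mathbb G}$-fixed vector $v$ is fixed by $\varphi_F(\mathbb G)$ if and only if $Fv$ converges. A $\hat{\mathbb G}$-stable subspace $W'$ is stable under $\varphi_F(\mathbb G)$ if and only if $F\cdot W'((t))$ is spanned by convergent vectors.

**Lemma 2.2.** *For any $n_0\ge1$, every marked morphism $\mathbb G\to G$ equals $\varphi_F$ for some gauge $F\equiv1\bmod t^{n_0}$.*

*Proof.* The morphism gives $K$-forms $M_W\subset\hat M(W)$. The functors $W\mapsto M_W$ and $W\mapsto M(W)$ are fibre functors on $\operatorname{Rep}G$ over $K$. Their tensor isomorphisms form a torsor under a $K$-form of $G$ [DM, §3], hence a smooth $K$-variety.

The identity of $\hat M(\cdot)$ is a $\hat K$-point of this variety. By the implicit function theorem it is a $z$-adic limit of $K$-points. A sufficiently close $K$-point extends to a tensor automorphism of $\hat M(\cdot)$, that is, to an equivariant $F\in G(\mathbb C((t)))$, with $F\equiv1\bmod t^{n_0}$ and $FM_W=M(W)$. The operator $F\Phi_0F^{-1}=A_F^{-1}\sigma$ preserves $M(W)$, so $A_F$ converges. ∎

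## 3. Proof of Theorem 1 for $|q|>1$

This is a logarithmic version of the Birkhoff–Guenther normal form ([BG], [RSZ]; see [PR] for arbitrary slopes). We use two facts from [S1], [PR]:

* every module has a filtration whose successive quotients each have a single slope, with the slopes increasing;
* formal isomorphisms between modules with a single slope converge.

**Lemma 3.1.** *If $W$ has the single slope $-\delta<0$, then $\Phi_0-1$ is injective on $W\otimes K_\infty$ and*
$$W\otimes K_\infty=(\Phi_0-1)(W\otimes K_\infty)\ \oplus\bigoplus_{0\le d<\delta}z^dW.$$
*This decomposition commutes with $m^{-1}\tau$.*

*Proof.* Write $u=\sum u_n$, where $u_n$ has exponents in $[n\delta,(n+1)\delta)$. The operator $\Phi_0=z^\delta a^{-1}\sigma$ maps block $n$ bijectively onto block $n+1$. For $n\ge0$ its inverse has norm $O(|q|^{-n\delta})$. Put $b=\sum_n\Phi_0^{-n}u_n$ and
$$y_n=\sum_{k>n}\Phi_0^{n-k}u_k\quad(n\ge0),\qquad y_n=-\sum_{k\le n}\Phi_0^{n-k}u_k\quad(n<0).$$
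Then $y=\sum y_n$ converges and $u=(\Phi_0-1)y+b$.

Conversely, suppose $(\Phi_0-1)y=b$ lies in block $0$. Then $y=-\sum_{n\ge0}\Phi_0^nb$, which diverges unless $b=0$. Finally, $m^{-1}\tau$ commutes with $\Phi_0$ and preserves the blocks. ∎

Put $\Delta(z)=\sum z^d\Delta_{\delta,d}$, which is a finite sum. Then $(W,\Delta)\mapsto(M(W),e^{-\Delta(z)}\Phi_0)$ is a tensor functor.

*It is essentially surjective.* By the two quoted facts, every module has the form $(M(W),B^{-1}\Phi_0)$, where $\log B\in M(\operatorname{End}W)$ has only negative slopes. Take $Y\in M(\operatorname{End}W)$ of slope $-\delta$. Conjugation by $e^Y$ replaces $B$ by $\Phi(e^Y)Be^{-Y}$. This adds $\Phi(Y)-Y$ to the component of $\log B$ of slope $-\delta$, and otherwise changes only components of smaller slope. Lemma 3.1 and induction on $\delta$ bring $\log B$ to the form $\Delta(z)$.

*It is fully faithful.* Using internal Hom, it suffices to determine the nonzero $x\in M(W)$ with $\Phi_0x=e^{\Delta(z)}x$. The component of $x$ of largest slope is fixed by $\Phi_0$. So it is a constant $v$ of slope $0$, fixed by $a$ and $m$.

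Suppose that $x^{(-\delta')}=0$ and $\Delta_{\delta',d}v=0$ for $0<\delta'<\delta$. The equation in slope $-\delta$ then reads
$$(\Phi_0-1)x^{(-\delta)}=\sum_dz^d\Delta_{\delta,d}v .$$
Both sides vanish by Lemma 3.1. Hence $x=v$, and $v$ is a morphism from the unit object in $\mathcal W$.

*It is compatible with formalisation.* The operator $\Phi_0-1$ is bijective on formal series of negative slope. So there is a unique formal $F$ such that $F-1$ has only negative slopes and $\Phi(F)=e^{\Delta(z)}F$. It is the unique formal isomorphism from $\hat M(W)$ that induces the identity on the graded module. It is therefore functorial and compatible with tensor products. ∎

## 4. Products of small divisors

In §§4–7 we assume $\log q=2\pi i\theta$ with $\theta$ real and irrational. We write $\|x\|$ for the distance from a real number $x$ to $\mathbb Z$. The letter $C$ denotes constants that may change from line to line.

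For each $n$, Dirichlet's theorem gives coprime integers $l,N$ with
$$1\le N\le2n,\qquad\eta:=|\theta-l/N|\le\frac1{2nN}.\tag{4.1}$$

**Lemma 4.1.**

(a) *If $|q^k-c|\ge C^{-k}$ for all $k\ge1$, then $\prod_{k=1}^n|q^k-c|\ge C_1^{-n}$ for some $C_1$ and all $n$.*

(b) $\prod_{k=1}^n|q^k-1|\ge C^{-n}(n\eta)^{\lfloor n/N\rfloor}$.

(c) *For every finite $\Sigma\subset\mathbb C^*$ there is $R$ such that, for every $B>1$, there are arbitrarily large real $k$ with*
$$\prod_{c\in\Sigma}\ \prod_{k/B<i\le k}\min(1,|q^i-c|)\ge R^{-k}.$$

Part (a) should be compared with [DV, Prop. 1.1]. The additional condition on $q$ stated there is not needed.

*Proof.* Values of $c$ off the unit circle are harmless. So write $c=e^{2\pi i\gamma}$ and estimate $\|k\theta-\gamma\|$. In (a) and (b) we may take $n$ so large that $N\ge3$.

Split $[1,n]$ into residue classes modulo $N$. Call the class of $k$ *far* if $\|kl/N-\gamma\|\ge1/N$. In that case (4.1) gives $\|k\theta-\gamma\|\ge\frac12\|kl/N-\gamma\|$. Among far classes, the $j$-th smallest value of $\|kl/N-\gamma\|$ is at least $j/2N$. So the far classes together contribute at least
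$$\big(N!/(4N)^N\big)^{n/N+1}\ge(4e)^{-3n}.$$

(b) For $\gamma=0$, the only other class is that of $0$. With $J=\lfloor n/N\rfloor$, it contributes $J!(N\eta)^J\ge(n\eta/2e)^J$.

(a) There are at most two other classes. Write one as $\{k_0+jN:0\le j\le J\}$ with $k_0\le N$. On this class $\|k\theta-\gamma\|=|x_j|$, where $x_j=x_0+jh$ is a real progression in $[-\frac12,\frac12]$. Let $j_0$ minimise $|x_j|$. For $j\ne j_0$,
$$|x_j|\ge\max\big(|x_{j_0}|,\tfrac12|j-j_0||h|\big)\ge\frac{|j-j_0|}{3J}|x_0|.$$
Hence $\prod|x_j|\ge|x_{j_0}|(|x_0|/6e)^J$. By hypothesis $|x_{j_0}|\ge C^{-n}$ and $|x_0|\ge C^{-N}$. Since $JN\le n$, this proves (a).

(c) Let $s=\#\Sigma$, and let $D$ be a large continued fraction denominator of $\theta$. The points $i\theta$, $1\le i\le D$, are $1/2D$-separated modulo $1$. So for each $c$, at most one such $i$ has $\|i\theta-\gamma\|<1/4D$. One of the $s+1$ disjoint intervals $(k/B,k]$, with $k=D,D/B,\dots,D/B^s$, contains none of these indices. On that interval, the $j$-th smallest value of $\|i\theta-\gamma\|$ is at least $j/8D$.

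Choose a small $\epsilon>0$ with $(3\epsilon/8eB^s)^{3\epsilon}\ge e^{-1}$. For large $D$, equidistribution shows that the number $n'$ of values below $\epsilon$ is at most $3\epsilon k$. Their product is at least $(n'/8eD)^{n'}\ge e^{-k}$.

Equidistribution applied to $\log\max(\epsilon,\|x\|)$ shows that the remaining values have product at least $e^{-2k}$. So $R=e^{3s}$ works. ∎

We will also use an elementary estimate. Let $A=a+\sum_{j\ge1}A_jt^j$ with $|A_j|\le C_*^j$ and $C_*\ge1$. Put $S_i=\sum_{l\le i}|x_l|C_*^{-l}$. If $x(Qt)=A(t)x(t)$ holds in degree $i$, then
$$S_i\le\big(1+|(Q^i-a)^{-1}|\big)S_{i-1}.\tag{4.2}$$

## 5. Convergence and density for $|q|=1$

**Theorem 5.1.** *Let $G\subset GL(W)$ be an algebraic group containing commuting elements $a,m$ with $m^r=1$. Let $A\in G(\mathbb C\{t\})$ be equivariant. Assume that $A\equiv a\bmod t^{n_0}$, with $n_0\geq 1$, and that $p^k-a$ is invertible for $k\ge n_0$.*

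*Let $v\ne0$ be fixed by $a$ and $m$, and let $\xi$ be an $m$-invariant linear form with $\xi(v)=1$. Let $x\equiv v\bmod t^{n_0}$ be the formal solution of $x(pt)=A(t)x(t)$.*

(i) *If the tangent space $T$ to $X=Gv$ at $v$ has no weight in $\Lambda$, then $x$ converges.*

(ii) *If $X=G[v]$ is closed in $\mathbb P(W)$ and its tangent space $T$ at $[v]$ has no weight in $\Lambda$, then $x/\xi(x)$ converges.*

Nothing is assumed about the other weights of $W$. The proof replaces $p$ by a variable $Q$. The nonlinear equation on $X$ locates the poles of the coefficients, and the linear equation on $W$ bounds their orders.

*Proof.* Let $x(Q,t)=\sum x_n(Q)t^n\equiv v\bmod t^{n_0}$ solve $x(Q,Qt)=A(t)x(Q,t)$. The $x_n(Q)$ are rational functions, and $x(p,t)=x$. Put $w=\dim W$ and
$$L_n(Q)=\prod_{k=n_0}^n\det(Q^k-a\mid W),\qquad D_n(Q)=\prod_{k=n_0}^n\det(Q^k-a\mid T[k]).$$
The space $T$ is a subquotient of $W$. So the hypotheses give
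$$|p^k-\alpha|\ge C^{-k}\quad\text{for } k\ge n_0 \text{ and } \alpha\in\operatorname{spec}(a\mid T[k]).\tag{5.1}$$
Lemma 4.1(a), applied to each class of $k$ modulo $r$, gives $|D_n(p)|\ge C^{-n}$.

**Step 1: size.** Choose $\kappa\in(0,1)$ such that $a$ has no eigenvalue of modulus in $(1,e^{2\kappa}]$. Let $\Gamma_n$ be the circle $|Q|=e^{\kappa/n}$. For $Q\in\Gamma_n$ and $1\le i\le n$, we have $|(Q^i-a)^{-1}|\le C(n/i)^w$. By (4.2) and the inequality $n^n/n!\le e^n$,
$$|x_i(Q)|\le C^n\qquad(i\le n,\ Q\in\Gamma_n).\tag{5.2}$$

**Step 2: location of the poles.** Choose local coordinates $u\in T$ on $X$ that linearise $m$. The equation on $X$ becomes $u(Qt)=\Psi(t,u(t))$, where $\Psi(t,0)=O(t^{n_0})$ and $\partial_uΨ(0,0)=a$. It has a unique solution $u=\sum_{k\ge n_0}u_k(Q)t^k$ over $\mathbb C(Q)$.

By uniqueness $u$ is equivariant, so $u_k$ takes values in $T[k]$. Moreover $(Q^k-a)u_k$ is a polynomial in the earlier coefficients. Hence the poles of $u_n$ are zeros of $D_n$.

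**Step 3: orders of the poles.** The linear recursion shows that $L_nx_i$ is a polynomial for $i\le n$. Put $P_n=D_n$ in case (i), and $P_n=D_n\prod_{k=1}^n(Q^{rk}-1)$ in case (ii).

Let $n\ge2n_0$ and $s=(4r+1)w$. We claim that every zero $Q_0$ of $P_n$ satisfies
$$\operatorname{ord}_{Q_0}L_n\le s\operatorname{ord}_{Q_0}P_n.\tag{5.3}$$
If $Q_0$ is not a root of unity, the left side is at most $w$. If $Q_0$ has order $M$, the left side is at most $w(n/M+1)$. In that case the vanishing of the factors of $P_n$ at $Q_0$ is periodic in $k$, with period $rM$. So $\operatorname{ord}_{Q_0}P_n\ge\max(1,n/4rM)$, and (5.3) follows.

In case (i), the curve $u$ is $x(Q,t)$. So $D_n^sx_n$ is a polynomial, bounded by $C^n$ on $\Gamma_n$. The maximum principle and the bound $|D_n(p)|\ge C^{-n}$ give $|x_n(p)|\le C^n$. This proves (i).

**Step 4: the scalar factor in case (ii).** Let $y(Q,t)$ be the lift of $u$ with $\xi(y)=1$. Then
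$$A(t)y(Q,t)=e^{\gamma}\,y(Q,Qt),\qquad\gamma=\sum_{k\ge1}\gamma_k(Q)z^k,$$
and therefore
$$x=e^fy,\qquad f=\sum_{k\geq 1}\frac{\gamma_k(Q)}{Q^{rk}-1}z^k.$$
The coefficients of $t^n$ in $y$ and $\gamma$ have poles only at zeros of $D_n$. We must remove the poles of $f$ at roots of unity very close to $p$.

For a root of unity $\zeta$, let $N(\zeta)$ be the order of $\zeta^r$. For a large constant $b$, put
$$\mathcal Z=\{\zeta:|\zeta-p|\le e^{-bN(\zeta)}\}.$$
Each value of $N$ occurs at most once in $\mathcal Z$.

Let $\zeta\in\mathcal Z$ and $N=N(\zeta)$. Reduce $k$ modulo $rN$ into $[n_0,n_0+rN)$ and apply (5.1). For $b$ large this gives
$$|\zeta^k-\alpha|\ge C^{-N}\quad\text{for all } k \text{ and all } \alpha\in\operatorname{spec}(a\mid T[k]).\tag{5.4}$$
In particular $D_n(\zeta)\ne0$ for all $n$.

*Claim. There is $\delta>0$, independent of $\zeta\in\mathcal Z$, such that $|\gamma_k(\zeta)|\le\delta^{-rk}$ whenever $N\mid k$.*

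Write $\zeta^N=\omega^j$ and put
$$g(t)=m^{-j}A(\zeta^{N-1}t)\cdots A(\zeta t)A(t).$$
Equivariance gives $g(\zeta t)=A(t)g(t)A(t)^{-1}$ and
$$g(t)y(\zeta,t)=\mu(t)y(\zeta,t),\qquad\log\mu=N\sum_{N\mid k}\gamma_k(\zeta)z^k.$$
The characteristic polynomial of $g(t)$ is invariant under $t\mapsto\zeta t$, so it is constant modulo $t^N$. On a fixed disc we have $|g(t)|\le C^N$. By Schwarz's lemma, every eigenvalue of $g(t)$ lies within $(C|t|)^{N/w}$ of the spectrum of $g(0)$. Hence, along a path in $|t|<\delta$, a continuous branch of eigenvalues moves by at most $2w(C\delta)^{N/w}$.

The eigenvalues of $g(0)$ on $T$ are the numbers $(\alpha\zeta^{-k})^N$, with $\alpha\in\operatorname{spec}(a\mid T[k])$. Their distance from $1$ is at least $C^{-N}$. This is clear if $|\alpha|\ne1$, and follows from (5.4) if $|\alpha|=1$.

Let $Y$ be the connected component of $(0,[v])$ in the analytic set
$$\{(t,\ell):|t|<\delta,\ \ell\in X,\ g(t)\ell=\ell\}.$$
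At a point of $Y$, let $\mu'$ be the eigenvalue of $g(t)$ on $\ell$. The eigenvalues of $g(t)$ on $T_\ell X$ have the form $\beta/\mu'$, with $\beta\in\operatorname{spec}g(t)$. Follow $\mu'$ and these $\beta$ along paths in $Y$. If $\delta$ is small, independently of $N$, then $|\mu'-1|<\frac12$ and $\beta\ne\mu'$ everywhere on $Y$.

By the implicit function theorem, the projection of $Y$ to the disc is a local isomorphism. It is proper because $X$ is projective. Hence it is a covering, and so an isomorphism. By formal uniqueness, its inverse has Taylor series $[y(\zeta,t)]$.

Thus $\mu=\mu'$ is holomorphic on $|t|<\delta$, with $|\log\mu|\le1$. Cauchy's inequalities prove the claim.

**Step 5: conclusion.** The sum of the polar parts of $f$ at the points of $\mathcal Z$ is
$$h(Q,t)=\sum_{\zeta\in\mathcal Z}\frac1{Q-\zeta}\sum_{N(\zeta)\mid k}\frac{\zeta\,\gamma_k(\zeta)}{rk}z^k .$$
Each coefficient of $h$ is rational in $Q$. By the claim, $|h|\le2n/\kappa$ for $Q\in\Gamma_n$ and $|t|\le\delta/2$.

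Put $\tilde x=e^{-h}x=e^{f-h}y$. The second expression shows that the poles of $\tilde x_n$ are zeros of $P_n$ lying outside $\mathcal Z$. The first shows that their orders are bounded by those of $L_n$. With (5.2), it also shows that $|\tilde x_n|\le C^n$ on $\Gamma_n$.

Take $l,N,\eta$ as in (4.1), and put $\zeta=e^{2\pi il/rN}$. Then $N(\zeta)=N$ and $|p-\zeta|\le2\pi\eta$. Define the polynomial
$$\Pi_n=\begin{cases}P_n\big/\big(n(Q-\zeta)\big)^{\lfloor n/N\rfloor}&\text{if }\zeta\in\mathcal Z,\\ P_n&\text{otherwise.}\end{cases}$$
By (5.3), $\Pi_n^s\tilde x_n$ is a polynomial. It is bounded by $C^n$ on $\Gamma_n$.

Lemma 4.1(b) gives $|\Pi_n(p)|\ge C^{-n}$. Indeed, in the first case the power of $n\eta$ cancels, and in the second case $2\pi\eta>e^{-bN}$. The maximum principle now shows that $\tilde x(p,t)$ converges. Hence so does $x/\xi(x)=\tilde x/\xi(\tilde x)$. ∎

**Lemma 5.2.** *The element $\lambda$ is central in every algebraic quotient of $\mathbb G$.*

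*Proof.* Let $W$ be a representation of $\mathbb G$, given by a gauge $F\equiv1\bmod t^{n_0}$ with $n_0$ large. For a slope $\mu$, split $W=W_1\oplus W_2$ into slopes $\le\mu$ and slopes $>\mu$. Write $z^{-\mu}A_F=(A_{ij})$ in blocks. Then $A_{11}^{-1}$ is holomorphic, and the other three blocks are $O(t)$.

The spaces $FW_1$ and $FW_2$ are the graphs of formal matrices $Y$ and $Y'$ that satisfy
$$Y=\sigma^{-1}\big((A_{21}+A_{22}Y-\sigma(Y)A_{12}Y)A_{11}^{-1}\big),$$
$$Y'=A_{11}^{-1}\big(\sigma(Y')(A_{21}Y'+A_{22})-A_{12}\big).$$
The right-hand sides are $t$-adic contractions. They are also contractions of the unit ball of bounded holomorphic matrices on a small disc, because $\sigma$ is an isometry there. So $Y$ and $Y'$ converge. By (2.1), $W_1$ and $W_2$ are $\mathbb G$-stable. ∎

**Proposition 5.3 (density).** *Every algebraic quotient $G$ of $\mathbb G$ is $\Lambda$-generated.*

*Proof.* Let $H$ be generated by $\rho(\hat{\mathbb G})$ and the $\exp\mathfrak g_c$, $c\in\Lambda$. Suppose $H\ne G$. We first find a proper closed subgroup $H'\supset H$ such that $G/H'$ is affine or projective. Put $U=R_uG$.

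* If $HU=G$, then $G/H=U/(U\cap H)$ is affine.
* If $HU\ne G$ and $HU/U$ is reductive, then $G/HU$ is affine.
* Otherwise $HU/U$ normalises a nontrivial connected unipotent subgroup of $G/U$. By the Borel–Tits theorem [BT], it normalises a proper parabolic subgroup of $G^0/U$. Let $H'$ be the preimage of the normaliser of that parabolic subgroup.

Thus $G/H'$ is the orbit of a vector $v$, or the closed orbit of a line $[v]$, in some representation $W$. Its tangent space $\mathfrak g/\mathfrak h'$ has no weight in $\Lambda$.

We may assume that $Gv$ spans $W$. The commutator $e^{2\pi i\lambda}$ of $m$ and $a$ is central and fixes $v$, so $a$ and $m$ commute on $W$. In the projective case, adjoin the scalars to the image of $G$ and rescale $a$ and $m$ so that they fix $v$. This changes neither the orbit nor its tangent weights.

Write the quotient map as $\varphi_F$, with $F\equiv1\bmod t^{n_0}$ and $n_0$ large. Since $\lambda$ is central, $A=\sigma(F)aF^{-1}$ converges. Theorem 5.1 applies to $x=Fv$. By (2.1), the image of $\mathbb G$ lies in $H'$, a contradiction. ∎

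## 6. Two constructions of divergent series

Let $\mathfrak c$ be the cardinality of the continuum. Write $W_\Lambda=\bigoplus_{c\in\Lambda}W_c$.

**Lemma 6.1.** *Let $M\in\mathcal E$ have formal datum $W$, with $\lambda=0$ and $W_\Lambda\ne0$. Then the space $\{x\in\hat M:\Phi x-x\in M\}/M$ has dimension at least $\mathfrak c$.*

*Proof.* By Lemma 2.2, we may identify $M$ with the convergent equivariant series, where $\Phi=A^{-1}\sigma$ and $A=a+O(t)$. Put $\nabla x=\sigma x-Ax$ and $|x|_\delta=\sum|x_i|\delta^i$.

We first show that there is $\delta>0$ with the following property. For every $j\ge2$, there is a nonzero equivariant polynomial $y$, of arbitrarily high valuation, with
$$|\nabla y|_\delta\le|y|_{1/j}/j.\tag{6.1}$$
Since $W_\Lambda\neq0$, there are arbitrarily large $n$ and unit vectors $u\in W[n]$ with $|(p^n-a)^{-1}u|\ge2j^{n+1}$. Let $x=O(t^n)$ solve $\nabla x=ut^n$, and let $y$ be its truncation to degrees $\le k$, where $k\geq n$. Then $|y|_{1/j}\ge2j$.

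Take $B>\log_2j$, and apply Lemma 4.1(c) with $p$ in place of $q$ and $\Sigma=\operatorname{spec}a$. Together with (4.2), it gives $R\ge1$, independent of $j$, and arbitrarily large $k$ such that
$$S_k\le R^kS_{k/B}\le R^kj^{k/B}|y|_{1/j}\le(2R)^k|y|_{1/j}.$$
The series $\nabla y-ut^n$ has terms only in degrees $i>k$, and these are bounded by $C_*^iS_k$. With $\delta=1/(4RC_*)$ we get $|\nabla y|_\delta\le1+2^{1-k}|y|_{1/j}$. For large $k$ this proves (6.1).

Now choose such polynomials $y_1,y_2,\dots$ with disjoint supports, normalised so that $|y_s|_{2^{-s}}=1$ and $|\nabla y_s|_\delta\le2^{-s}$. For every bounded sequence $(b_s)$, the series $\nabla\sum b_sy_s$ converges. But $\sum b_sy_s$ can converge only if $b_s\to0$. Since $\dim\ell^\infty/c_0=\mathfrak c$, the lemma follows. ∎

**Lemma 6.2.** *Let $G$ be a marked algebraic group in which $\lambda$ is central, and let $N$ be a connected closed normal subgroup. There are $\mathfrak c$ gauges $F_\alpha\in N(\mathbb C[[t]])$ such that, for any distinct $\alpha_1,\dots,\alpha_k$, the Lie algebra of the image of*
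$$(\varphi_{F_{\alpha_1}},\dots,\varphi_{F_{\alpha_k}}):\mathbb G\to G^k$$
*contains $\mathfrak n_\Lambda^{\,k}$.*

*Proof.* If $\mathfrak n_\Lambda=0$, take all $F_\alpha=1$. Assume $\mathfrak n_\Lambda\neq0$, and take norms in a fixed faithful representation.

*The building block.* Let $D\in\mathfrak n_\Lambda$ be a joint eigenvector of $\operatorname{Ad}a_s$ and $\operatorname{Ad}m$, with $\operatorname{Ad}(a_s)D=\beta D$. For large $n$ with $D\in\mathfrak n[n]$, write $p^n=\beta e^{i\epsilon}$ with $0<|\epsilon|\le\pi$. Along these $n$ we have $\liminf|\epsilon|^{1/n}=0$.

For $0<\eta\le1$, consider the differential equation
$$i\epsilon\,uE'(u)-[\nu,E(u)]=\eta\,uDE(u),\qquad E(0)=1.$$
In every representation it has a unique formal solution, given by $(i\epsilon k-\operatorname{ad}\nu)E_k=\eta DE_{k-1}$. This solution is entire.

By uniqueness, $E$ is functorial, compatible with tensor products, and trivial on representations of $G/N$. So $E$ takes values in $N$. Uniqueness also gives $a_sE(u)a_s^{-1}=E(\beta u)$ and $mE(u)m^{-1}=E(\omega^nu)$.

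Hence $\mathsf E(t)=E(t^n)$ is equivariant, and $\Phi(\mathsf E)=e^{-\nu}E(e^{i\epsilon}t^n)e^\nu$. The matrix
$$B_s=e^{-s\nu}E(e^{is\epsilon}u)e^{s\nu}E(u)^{-1}$$
satisfies $B_0=1$ and $\partial_sB_s=\eta e^{is\epsilon}u\,(\operatorname{Ad}e^{-s\nu})(D)\,B_s$. Integrating over $0\le s\le1$ gives
$$|\Phi(\mathsf E)\mathsf E^{-1}-1|\le C\eta\qquad(|t|\le1),\tag{6.2}$$
with $C$ independent of $n$ and $\eta$. On the other hand,
$$\mathsf E=1+Xt^n+\cdots,\qquad X=\eta(i\epsilon-\operatorname{ad}\nu)^{-1}D.$$

*Infinite products.* Let $D_1,D_2,\dots$ run periodically through a basis of $\mathfrak n_\Lambda$ made of joint eigenvectors. We construct blocks $\mathsf E_j$ from $D_j$, with parameters $\eta_j,n_j,\epsilon_j,X_j$. For $S\subset\mathbb N$, put $F_S=\prod_{j\in S}\mathsf E_j$, with the factors in increasing order.

At step $j$ there are finitely many products $F_S$ with $S\subset[1,j-1]$, and all are entire. Make the following choices in order.

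1. Choose $\eta_j$ so small that appending $\mathsf E_j$ changes each $\Phi(F_S)F_S^{-1}$ by at most $2^{-j}$ on $|t|\le1$. This is possible by (6.2).
2. Choose $R_j\ge1$ such that each $F_S$ satisfies $|F_S-1|\le1/j$ on $|t|\le1/R_j$.
3. Choose $n_j>n_{j-1}$ with $\eta_j/|\epsilon_j|\ge(jR_j)^{n_j}$.

Then, for every $S\subset\mathbb N$, the product $F_S$ converges $t$-adically and is a gauge. Take $\mathfrak c$ infinite sets $S_\alpha$ with pairwise finite intersections, each a union of full periods of $(D_j)$. Put $F_\alpha=F_{S_\alpha}$.

*The image.* Let $F=(F_{\alpha_1},\dots,F_{\alpha_k})$, and let $G'\subset G^k$ be the image of $\varphi_F$. By Chevalley's theorem, $G'$ is the stabiliser of a line $\mathbb Cv$. Choose a linear form $\xi$ with $\xi(v)=1$. By (2.1), $y=Fv/\xi(Fv)$ converges.

Let $j$ lie in $S_{\alpha_1}$ and in no other $S_{\alpha_i}$, and view $X_j$ in the first factor. Let $y^{<j}$ be defined like $y$, using only the blocks of index less than $j$. Then
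$$y_{n_j}=y^{<j}_{n_j}+X_jv-\xi(X_jv)v.$$
For large $j$, choice 2 and Cauchy's inequality give $|y^{<j}_{n_j}|\le CR_j^{n_j}$. Choice 3 then gives
$$\operatorname{dist}(X_j,\mathfrak g')=o(\eta_j/|\epsilon_j|).$$

Let $V$ be the image in $\mathfrak g^k/\mathfrak g'$ of the first copy of $\mathfrak n_\Lambda$. Suppose $V\ne0$. Since $\operatorname{ad}\nu$ is nilpotent, some nonzero linear form $\ell$ on $V$ kills $(\operatorname{ad}\nu)V$. Then $\ell(X_j)=\eta_j\ell(D_j)/i\epsilon_j$.

For infinitely many of the indices $j$ considered, $\ell(D_j)$ equals a fixed nonzero number. This contradicts the distance estimate, so $V=0$. The same argument applies to each factor. ∎

## 7. Freeness for $|q|=1$

Let $\mathbb F$ be the Tannakian group of $\mathcal W$. Marked morphisms from $\mathbb F$ to an algebraic group $G$ correspond to families $\Delta_{c,i}\in\mathfrak g_c$, almost all zero. The image is generated by $\rho(\hat{\mathbb G})$ and the groups $\exp(\mathbb C\Delta_{c,i})$. So the algebraic quotients of $\mathbb F$ are exactly the $\Lambda$-generated groups. Theorems 1 and 2 will therefore follow from a marked isomorphism $\mathbb F\cong\mathbb G$.

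Call a proalgebraic group $\Lambda$-generated if all its algebraic quotients are. Call it *small* if its coordinate ring has dimension less than $\mathfrak c$.

**Proposition 7.1.** *Let $\Gamma$ be $\mathbb F$ or $\mathbb G$. Let $\pi:\Gamma\to\mathcal H$ and $\mathcal H'\to\mathcal H$ be marked surjections. Assume that $\mathcal H$ is small, that $\mathcal H'$ is $\Lambda$-generated, and that $N=\ker(\mathcal H'\to\mathcal H)$ is algebraic. Then $\pi$ lifts to a marked surjection $\Gamma\to\mathcal H'$.*

*Proof.* Choose an algebraic quotient $G$ of $\mathcal H'$ into which $N$ embeds, and put $H=G/N$. Then $\mathcal H'=\mathcal H\times_HG$, which is again small. Since $G$ is $\Lambda$-generated, $\lambda$ is central in $G$.

Write $\mathcal H=\varprojlim H_j$, using fewer than $\mathfrak c$ algebraic quotients $H_j$, each dominating $H$. Put $G_j=H_j\times_HG$. It suffices to find a marked lift $\psi:\Gamma\to G$ of $\Gamma\to H$ with the following property.

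$(*)$ For every $j$, the Lie algebra of the image of $\Gamma$ in $G_j$ contains $\mathfrak n_\Lambda$.

Indeed, this image surjects onto $H_j$, so its Lie algebra then contains $(\mathfrak g_j)_\Lambda$. The image also contains $\rho(\hat{\mathbb G})$, and so it equals $G_j$.

**The case $\Gamma=\mathbb F$.** Fewer than $\mathfrak c$ generators are nonzero in some $H_j$. Lift the finitely many that are nonzero in $H$ to elements of $\mathfrak g$ of the same weight. Send finitely many generators that vanish in every $H_j$ to a basis of weight vectors of $\mathfrak n_\Lambda$. Send all the others to $0$. Then $(*)$ holds.

**The case $\Gamma=\mathbb G$.** Filter $N$ by subgroups normal in $\mathcal H'$ and lift one step at a time. This reduces the problem to two cases: $N$ is reductive, possibly disconnected, or $N$ is a vector group that is a simple $\mathcal H'$-module.

Write $\mathbb G\to H$ as $\varphi_{\bar F}$ with $\bar F\equiv1\bmod t^{n_0}$. Take $n_0$ so large that $p^k\operatorname{Ad}(a)^{-1}-1$ is invertible on $\mathfrak g$ for $k\ge n_0$.

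*$N$ reductive.* There is a connected closed normal subgroup $Z\subset G$ with $\mathfrak g=\mathfrak n\oplus\mathfrak z$. To obtain it, note that $N$ embeds in $G/R_uG$. In that quotient, take the simple factors not in $N$ and a $G/G^0$-stable complementary subtorus of the connected centre of $G^0/R_uG$. Let $Z$ be the preimage of their product.

The map $Z\to H^0$ is an isogeny, so $\bar F$ lifts uniquely to a gauge $F_0\in Z(\mathbb C[[t]])$. Let $F_\alpha$ be given by Lemma 6.2 for $N^0$. Since $Z$ and $N^0$ commute, each $F_0F_\alpha$ is a gauge. It defines a marked lift $\psi_\alpha$, which agrees with $\varphi_{F_\alpha}$ modulo $Z$.

Let $\mathbb G_j=\ker(\mathbb G\to H_j)$. Call $\alpha$ *bad for $j$* if $\operatorname{Lie}\psi_\alpha(\mathbb G_j)\not\supset\mathfrak n_\Lambda$. Suppose that $k$ distinct indices are bad for $j$. Let $I$ and $I_j$ be the corresponding images of $\mathbb G$ and $\mathbb G_j$ in $(G/Z)^k$.

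By Lemma 6.2, $\operatorname{Lie}I\supset\mathfrak n_\Lambda^k$. By badness, $\operatorname{Lie}I_j\cap\mathfrak n_\Lambda^k$ has codimension at least $k$ in $\mathfrak n_\Lambda^k$. Hence
$$k\le\dim I-\dim I_j\le\dim H_j.$$
So each $j$ has only finitely many bad indices. As there are fewer than $\mathfrak c$ values of $j$, some $\alpha$ is bad for none of them. This $\psi_\alpha$ satisfies $(*)$.

*$N$ a simple vector group.* We first construct one marked lift. Lift $\log(\Phi(\bar F)\bar F^{-1})$ to an equivariant $b\in t^{n_0}\mathfrak g\{t\}$.

The equation $\Phi(F)=e^bF$ has a unique solution $F\equiv1\bmod t^{n_0}$ in $G(\mathbb C[[t]])$. Indeed, replacing $F$ by $F\exp(Xt^k)$ changes the error in degree $k$ by $(p^k\operatorname{Ad}(a)^{-1}-1)X$. By uniqueness in $G$ and in $H$, the solution $F$ is equivariant and lifts $\bar F$. It gives a marked lift $\psi_0:\mathbb G\to\mathcal H'$.

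If $\mathfrak n_\Lambda=0$, then $(*)$ holds. Otherwise, let $M\in\mathcal E$ correspond to the representation $N$ of $\mathbb G$. Let $x\in\hat M$ satisfy $\Phi x-x\in M$. Then $M\oplus K(\mathbf e+x)$ is a stable $K$-form of $\hat M\oplus\hat K\mathbf e$, where $\Phi\mathbf e=\mathbf e$.

This form defines an action of $\mathbb G$ on $N\oplus\mathbb C\mathbf e$. We obtain an algebraic cocycle $c_x(g)=g\mathbf e-\mathbf e$ with values in $N$, which vanishes on $\hat{\mathbb G}$. The map $x\mapsto c_x$ is linear, by Baer sum, and its kernel is $M$. By Lemma 6.1, these cocycles form a space of dimension at least $\mathfrak c$.

Each $c_x\psi_0$ is a marked lift of $\pi$. By simplicity, its image either contains $N$ or meets $N$ trivially. If none of these lifts were surjective, they would all factor through $\mathcal H$. Then every $c_x$ would lie in $\mathcal O(\mathcal H)\otimes N$, which has dimension less than $\mathfrak c$. This is a contradiction. ∎

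**End of the proofs of Theorems 1 and 2.** The group $\mathbb F$ is $\Lambda$-generated, and so is $\mathbb G$ by Proposition 5.3. Each of $\mathcal W$ and $\mathcal E$ has at most $\mathfrak c$ isomorphism classes of objects. So $\mathcal O(\mathbb F)$ and $\mathcal O(\mathbb G)$ have spanning families indexed by the initial ordinal of $\mathfrak c$.

We construct increasing chains of Hopf subalgebras $\mathcal A_\beta\subset\mathcal O(\mathbb F)$ and $\mathcal B_\beta\subset\mathcal O(\mathbb G)$, for $\beta<\mathfrak c$. They will have dimension at most $|\beta|+\aleph_0$, and there will be compatible isomorphisms $\mathcal A_\beta\cong\mathcal B_\beta$ respecting the markings. Start with $\mathbb C$, and take unions at limit ordinals.

At a successor step, adjoin to $\mathcal A_\beta$ a finitely generated Hopf subalgebra containing the $\beta$-th element of the spanning family. The corresponding surjection of groups has algebraic kernel. By Proposition 7.1 for $\mathbb G$, the isomorphism extends to an embedding of the enlarged algebra in $\mathcal O(\mathbb G)$. Then do the same with the roles of $\mathbb F$ and $\mathbb G$ exchanged.

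The union of these isomorphisms is a marked isomorphism $\mathbb F\cong\mathbb G$. ∎

## 8. Proof of Theorem 3

Let $H=\rho(\hat{\mathbb G})$ be the image of a marking. It is generated by $\exp(\mathbb C\lambda)$, $a$ and $m$. The subgroup generated by $\exp(\mathbb C\lambda)$ and $a^r$ is central of finite index. So $H^0=S\times\exp(\mathbb C\nu)$ is central in $H$, where $S$ is a torus. The group $H/S$ is commutative, has unipotent identity component of dimension at most $1$, and is generated by $a$ and $m$.

Write $\langle\!\langle S\rangle\!\rangle$ for the normal closure of $S$ in $G$. It follows that:

**(8.1)** If $G=\langle\!\langle S\rangle\!\rangle H$, then $\langle\!\langle S\rangle\!\rangle=L(G)$ and (V) holds.

**Part 1, necessity.** By Theorem 1, $G=U^-\rtimes H$, where $U^-$ is unipotent and $\operatorname{ad}\lambda$ has only negative eigenvalues on $\mathfrak u^-$. So $S$ is a maximal torus, and a multiple of $\lambda$ is the required cocharacter. The group $G/R_uG=H/\exp(\mathbb C\nu)$ has central identity component. Finally $\mathfrak u^-=[\lambda,\mathfrak u^-]$, so $U^-\subset\langle\!\langle S\rangle\!\rangle$ and (8.1) applies.

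**Part 1, sufficiency.** Take a Levi decomposition $G=U\rtimes R$. Then $T=R^0$ is a central torus of $R$. Since $T$ is divisible, we can lift two generators of $R/T$ to elements $g_1,g_2$ of finite order. Their commutator $g_2g_1g_2^{-1}g_1^{-1}$ is a torsion element of $T$. It therefore equals $e^{2\pi i\lambda}$ for a rational cocharacter $\lambda$ of $T$.

Add to $\lambda$ a large multiple of the given cocharacter. We may then assume that every nonzero weight of $T$ in $\mathfrak g$ takes a value at most $-\dim G$ on $\lambda$.

Split $\mathfrak u=\mathfrak u_0\oplus\mathfrak u^-$ into zero and nonzero weights. Then $\mathfrak u^-$ is an ideal, $L(G)=T\exp\mathfrak u^-$, and $\mathfrak u_0\cong\operatorname{Lie}V(G)$. By (V), $\mathfrak u_0=\mathbb C\nu$ for some $\nu$, possibly zero, that is fixed by $R$.

Choose $s\in T$ whose coordinates are multiplicatively independent elements of $C_0$. The marking $(\lambda,sg_1e^\nu,g_2)$ has image $R\exp\mathfrak u_0$.

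For each joint eigenspace of $\operatorname{ad}\lambda$ and $\operatorname{Ad}m$ in $\mathfrak u^-$, at least $\dim G$ indices $(\delta,d)$ are available. Choose the $\Delta_{\delta,d}$ so that they span $\mathfrak u^-$. By Theorem 1, the resulting Galois group is $G$.

**Part 2, necessity.** If $c\in\Lambda$, then $c^k\in\Lambda$ for all $k\ge1$. As $1\notin\Lambda$, the set $\Lambda$ contains no torsion class.

Some power of $a_s$ lies in $S$, so all weights on the centraliser of $S$ in $\mathfrak g$ are torsion. Hence $\mathfrak g_\Lambda\subset[\mathfrak s,\mathfrak g]$. By Theorem 2, (8.1) applies.

Take $g_2=m$, and let $g_1$ be an element of finite order in $a_sS$. Their commutator lies in the torus generated by $\exp(\mathbb C\lambda)$, which is central by Lemma 5.2.

**Part 2, sufficiency.** Enlarge $S$ so that it contains the given central torus. Choose a central rational cocharacter $\lambda$ with $e^{2\pi i\lambda}=g_2g_1g_2^{-1}g_1^{-1}$.

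The group generated by $S,g_1,g_2$ is reductive and acts trivially on $\operatorname{Lie}V(G)$. So it fixes some $\nu\in\mathfrak g$ whose image spans $\operatorname{Lie}V(G)$. Replace $\nu$ by its nilpotent part.

By Baire's theorem, there is $s$ in the maximal compact subgroup of $S$ such that $\chi(s)u\in\Lambda$ for every character $\chi\ne1$ of $S$ and every torsion class $u$. In particular, the class of $\chi(s)$ is never torsion. Write $s=s_0q^\beta$, where $\beta$ is a rational cocharacter of $S$ and $s_0$ has coordinates in $C_0$.

Consider the marking $(\lambda,\ s_0g_1e^\nu,\ g_2e^{-2\pi i\beta})$. Its image contains $S$, $g_1$, $g_2$ and $\exp(\mathbb C\nu)$. On the $\chi$-eigenspace of $S$ in $\mathfrak g$, its weights have the form $\chi(s)u$ with $u$ torsion. So $\mathfrak g_\Lambda\supset[\mathfrak s,\mathfrak g]$.

The Lie algebra generated by $\mathfrak s$ and $[\mathfrak s,\mathfrak g]$ is an ideal stable under $g_1$ and $g_2$. Hence the subgroup generated by the marking and $\exp\mathfrak g_\Lambda$ contains $\langle\!\langle S\rangle\!\rangle=L(G)$. It also surjects onto $V(G)$. So it equals $G$, and Theorem 2 applies.

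For connected $G$, take $S$ to be a maximal torus and $g_1=g_2=1$.

**Part 3.** With the trivial marking, all of $\mathfrak g$ has weight $1\in\Lambda$. Apply Theorem 2. ∎

## References

[AK] D. Anosov, A. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).

[Be] J.-P. Bézivin, *Sur les équations fonctionnelles aux q-différences*, Aequationes Math. 43 (1992).

[BG] G. Birkhoff, P. Guenther, *Note on a canonical form for the linear q-difference system*, Proc. Nat. Acad. Sci. USA 27 (1941).

[BT] A. Borel, J. Tits, *Éléments unipotents et sous-groupes paraboliques de groupes réductifs I*, Invent. Math. 12 (1971).

[Bu] V. Bugeaud, *Local Galois group of irregular q-difference equations*, Ann. Inst. Fourier 68 (2018), 901–964.

[DM] P. Deligne, J. Milne, *Tannakian categories*, in Lecture Notes in Math. 900 (1982).

[DV] L. Di Vizio, *Local analytic classification of q-difference equations with |q|=1*, arXiv:0802.4223.

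[PM] R. Pérez-Marco, *Total convergence or general divergence in small divisors*, Comm. Math. Phys. 223 (2001).

[PR] M. van der Put, M. Reversat, *Galois theory of q-difference equations*, arXiv:math/0507098.

[PS] M. van der Put, M. Singer, *Galois Theory of Difference Equations*, Lecture Notes in Math. 1666 (1997).

[RS2] J.-P. Ramis, J. Sauloy, *The q-analogue of the wild fundamental group (II)*, Astérisque 323 (2009), 301–324.

[RS3] J.-P. Ramis, J. Sauloy, *The q-analogue of the wild fundamental group and the inverse problem of the Galois theory of q-difference equations*, Ann. Sci. Éc. Norm. Supér. 48 (2015); arXiv:1207.0107.

[RSZ] J.-P. Ramis, J. Sauloy, C. Zhang, *Local analytic classification of q-difference equations*, Astérisque 355 (2013).

[S1] J. Sauloy, *La filtration canonique par les pentes d'un module aux q-différences et le gradué associé*, Ann. Inst. Fourier 54 (2004).

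[S2] J. Sauloy, *Théorie analytique locale des équations aux q-différences de pentes arbitraires*, arXiv:2006.03237.

[SV] Y. Soibelman, V. Vologodsky, *Noncommutative compactifications and elliptic curves*, Int. Math. Res. Not. (2003).

[SZ] J. Sauloy, C. Zhang, *On the vanishing of coefficients of the powers of a theta function*, arXiv:2007.16092.

[W] M. Wibmer, *Free proalgebraic groups*, Épijournal Géom. Algébrique 4 (2020).
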